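\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\diag}{\mathrm{diag}}

\begin{document}

\begin{center}
{\Large {\bf A Hamilton-Ivey Estimate for the K\"{a}hler-Ricci Flow\\[2mm] on Threefolds and Fourfolds}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{1. Introduction}

\setcounter{section}{1} \setcounter{equation}{0}
\qquad We study how the K\"{a}hler-Ricci flow improves the positivity of curvature. On a connected complex manifold $M$ of dimension $m$, the flow deforms a K\"{a}hler metric by
\begin{equation}
\frac{\partial}{\partial t}g_{i\bar j}(x,t)=-R_{i\bar j}(x,t).
\end{equation}
A solution is complete if every metric $g(t)$ is complete, and ancient if it is defined for $-\infty<t\leq 0$. We never assume that the curvature is bounded.

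In real dimension three, the estimate of Hamilton [14] and Ivey [15] says that the negative part of the curvature is negligible wherever the curvature is large. Chen [8] showed that every complete three-dimensional ancient solution has nonnegative curvature. In higher dimensions such statements require some positivity to begin with. Brendle [3] and Brendle-Tsiamis [4] proved pinching estimates under positive isotropic curvature. Bamler, Cabezas-Rivas and Wilking [1], Li-Ni [16] and Cho-Li [11] found several curvature conditions which improve on ancient solutions. Recently Cao-Xie [6] proved that four-dimensional ancient solutions with nonnegative isotropic curvature have nonnegative curvature operator.

For K\"{a}hler metrics the basic condition is nonnegative holomorphic bisectional curvature. It is preserved by (1.1) on compact manifolds (Bando [2], Mok [18]) and for complete solutions of bounded curvature (Shi [20]). In a unitary frame, and for a complex $m\times m$ matrix $X$, put
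$$
R(X)=\sum R_{i\bar jk\bar l}X_{ij}\overline{X_{lk}},\qquad |X|^2=\sum|X_{ij}|^2,\qquad S=\sum R_{i\bar ij\bar j}.
$$
The bisectional curvature is nonnegative if $R(X)\geq0$ for all $X$ of rank one. The curvature operator is nonnegative if $R(X)\geq 0$ for all $X$. The first condition does not even give a sign to the sectional curvature. For example, $R_{i\bar jk\bar l}=\delta_{ik}\delta_{jl}$ satisfies it, but has $R(X)=-|X|^2$ for every skew-symmetric $X$. So Toponogov's theorem, the soul theorem and Hamilton's Riemannian Harnack inequality [13] do not apply to such metrics.

On complex surfaces, Chen-Zhu [10] and Chen-Tang-Zhu [9] showed that the two conditions agree for eternal and ancient solutions of bounded curvature. For $m\geq3$ they agree on $\kappa$-noncollapsed ancient solutions, since these are locally symmetric by the classification of Li [17]. But that hypothesis excludes all nonflat steady solitons of nonnegative bisectional curvature, such as those of Cao [5] and Chan-Conlon-Lai [7]. Without it, as far as we know, the question has been open for every $m\geq 3$, even if one asks only for nonnegative sectional curvature. We settle it for $m=3$ and $m=4$ by proving an estimate of Hamilton-Ivey type.\vskip 3mm

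{\bf \underline{Theorem}} \ \ \ For every $\varepsilon>0$ there is a constant $C(\varepsilon)$ with the following property. Let $g(t)$, $0\leq t\leq T$, be a complete solution of (1.1) of complex dimension $m\leq4$ whose holomorphic bisectional curvature is nonnegative. Then on $M\times(0,T]$ we have
\begin{equation}
R(X)\geq-\Big(\varepsilon S+\frac{C(\varepsilon)}{t}\Big)|X|^2\qquad\mbox{for all } X.
\end{equation}
\vskip 2mm

On ancient solutions it is enough to assume that the orthogonal bisectional curvature is nonnegative, that is, $R_{i\bar ij\bar j}\geq0$ for $i\neq j$ in every unitary frame.\vskip 3mm

{\bf \underline{Corollary}} \ \ \ Let $2\leq m\leq4$.
\begin{enumerate}
\item[(a)] Every complete ancient solution of (1.1) with nonnegative orthogonal bisectional curvature has nonnegative curvature operator.
\item[(b)] On a complete steady gradient K\"{a}hler-Ricci soliton with positive bisectional curvature, the curvature operator is positive on $(1,1)$-forms. In particular the sectional curvature is positive.
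\end{enumerate}

We expect the same for $m\geq5$, but our proof does not cover that case. It balances a term of size $S^2/4$ against $|\Ric|^2\geq S^2/m$, and $m=4$ is already the borderline.

The passage from nilpotent matrices to all matrices rests on a Riccati inequality, as in [10], [1] and [16]. For $m=2$ nothing more is needed, because a nilpotent $2\times2$ matrix has rank at most one. For $m=4$ there are three more conjugacy classes of nilpotent matrices. We cross them one at a time, measuring the negativity of $R$ against a weight which vanishes on the smaller classes. Section 2 contains the algebraic estimate, which is a weighted form of Wilking's second variation argument on adjoint orbits [21]. Section 3 deduces the theorem from it. There we use the localization of Chen [8], and we lower an optimal pinching constant in the manner of [11] and [6], a device which goes back to Brendle.

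\section*{2. Curvature along Nilpotent Orbits}

\setcounter{section}{2} \setcounter{equation}{0}
\qquad Taking the product with a flat factor, we may assume that $m=4$. Let $\Delta$ be half of the Riemannian Laplacian. In an evolving unitary frame the curvature tensor satisfies (see [2], [18])
\begin{equation}
\Big(\frac{\partial}{\partial t}-\Delta\Big)R=Q,\qquad
Q_{i\bar jk\bar l}=R_{i\bar jp\bar q}R_{q\bar pk\bar l}+R_{i\bar lp\bar q}R_{q\bar pk\bar j}-R_{i\bar pk\bar q}R_{p\bar jq\bar l}.
\end{equation}
Here $Q=Q_R$ is again a K\"{a}hler curvature tensor, and its scalar curvature is $|\Ric|^2=\sum|R_{i\bar j}|^2\geq S^2/4$.

Let $\mathfrak g$ be the space of complex $4\times4$ matrices, with its standard basis $E_{ij}$. A change of unitary frame acts on $\mathfrak g$ by conjugation. We regard $R$ as the Hermitian form $R(X,Y)=\sum R_{i\bar jk\bar l}X_{ij}\overline{Y_{lk}}$ on $\mathfrak g$, and denote its operator norm by $\|R\|$. Put
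$$
B_{ij}=R_{i\bar ij\bar j}=R(E_{ij})=R(E_{ii},E_{jj}),
$$
so that $S=\sum B_{ij}$. If the bisectional curvature is nonnegative and $S=0$, then all holomorphic sectional curvatures vanish and $R=0$. By compactness, there is an absolute constant $C_0$ such that nonnegative bisectional curvature implies
\begin{equation}
\|R\|\leq C_0S.
\end{equation}

There are an orthonormal basis $\{\varphi_\alpha\}$ of Hermitian matrices and real numbers $\lambda_\alpha$ such that $R_{i\bar jk\bar l}=\sum\lambda_\alpha(\varphi_\alpha)_{ji}(\varphi_\alpha)_{lk}$. Thus $R(X)=\sum\lambda_\alpha|\tr(\varphi_\alpha X)|^2$. Writing the second term of $Q_{i\bar jk\bar l}$ as $R_{i\bar qp\bar l}R_{q\bar jk\bar p}$, we find that the last two terms together equal
$$
\sum\lambda_\alpha\lambda_\beta(\varphi_\beta\varphi_\alpha)_{ji}[\varphi_\alpha,\varphi_\beta]_{lk}
=-\frac12\sum\lambda_\alpha\lambda_\beta[\varphi_\alpha,\varphi_\beta]_{ji}[\varphi_\alpha,\varphi_\beta]_{lk}.
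$$
Given $X$, define $W\in\mathfrak g$ by $R(Z,X)=\tr(WZ)$ for all $Z\in\mathfrak g$. Then
\begin{equation}
Q(X)=|W|^2+\frac12\sum\lambda_\alpha\lambda_\beta\,\big|\tr(X[\varphi_\alpha,\varphi_\beta])\big|^2.
\end{equation}

Let $\Sigma_0$ be the set of matrices of rank at most one. We introduce four more closed cones, each invariant under conjugation by $GL(4,\mathbb C)$, and a weight on each:
$$
\begin{array}{ll}
\Sigma_1=\{X^2=0\},\qquad & f_1(X)=|\Lambda^2X|,\\[1mm]
\Sigma_2=\{X^3=0\}, & f_2(X)=|X^2|,\\[1mm]
\Sigma_3=\{X^4=0\}, & f_3(X)=|X^3|^{2/3},\\[1mm]
\Sigma_4=\mathfrak g, & f_4(X)=(\mbox{spectral radius of }X)^2.
\end{array}
$$
Here $\Lambda^2X$ is the map $a\wedge b\mapsto Xa\wedge Xb$, and the norms are Hilbert-Schmidt norms. Each $f_k$ is continuous, unitarily invariant and homogeneous of degree two, and $f_k(X)\leq|X|^2$. The zeros of $f_k$ in $\Sigma_k$ lie in $\Sigma_{k-1}$.

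Let $1\leq k\leq3$, $X\in\Sigma_k$ and $f_k(X)>0$. For $k=1,2,3$ respectively, $X$ has Jordan type $(2,2)$, $(3,1)$, $(4)$, and it determines the flag
$$
\mathrm{im}\,X;\qquad \mathrm{im}\,X^2\subset\ker X^2;\qquad \ker X\subset\ker X^2\subset\ker X^3.
$$
Choose a unitary frame $e_1,\dots,e_4$ adapted to the flag. Let $\mathfrak p$ be the algebra of block upper triangular matrices which preserve the flag, and let $\mathfrak n\subset\mathfrak p$ consist of those with zero diagonal blocks. Then $X\in\mathfrak n\subset\Sigma_k$. On $\mathfrak n$ we have $f_k=|p|^{2/d}$, where $p$ and $d$ are given below. The last column defines a diagonal matrix $H=\diag(c_1,\dots,c_4)$.
$$
\begin{array}{c|c|c|c|c}
k&\mbox{block sizes}&p(X)&d&H\\ \hline
1&2,2&X_{13}X_{24}-X_{14}X_{23}&2&\frac12\diag(1,1,-1,-1)\\[1mm]
2&1,2,1&X_{12}X_{24}+X_{13}X_{34}&2&\frac12\diag(1,0,0,-1)\\[1mm]
3&1,1,1,1&X_{12}X_{23}X_{34}&3&\frac13\diag(1,0,0,-1)
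\end{array}
$$
Note that $E_{ij}\in\mathfrak n$ whenever $c_i>c_j$. The centralizer of $X$ lies in $\mathfrak p$ and has dimension $8,6,4$ in the three cases. Since $\dim\mathfrak p=12,11,10$ and $\dim\mathfrak n=4,5,6$, we obtain
\begin{equation}
[X,\mathfrak p]=\mathfrak n.
\end{equation}
For $k=1$ we use the singular value decomposition to arrange also that $X=X_{13}E_{13}+X_{24}E_{24}$ with $X_{13},X_{24}>0$.

We shall also need the bound
\begin{equation}
\mathrm{dist}(X,\Sigma_{k-1})\leq2\sqrt{f_k(X)}\qquad\mbox{for } X\in\Sigma_k,\ \ k=2,3,4.
\end{equation}
For $k=2$, one of the vectors $(X_{12},X_{13})$ and $(X_{24},X_{34})$ has length at least $\sqrt{f_2}$. Changing the other by at most $\sqrt{f_2}$ makes $p$ vanish. For $k=3$, delete the smallest of $X_{12},X_{23},X_{34}$. For $k=4$, make $X$ upper triangular in a unitary frame and delete the diagonal.

The next lemma estimates the reaction term at a matrix where a pinching inequality is an equality.\vskip 3mm

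{\bf \underline{Lemma 1}} \ \ \ Let $R$ be a K\"{a}hler curvature tensor on $\mathbb C^4$ with nonnegative bisectional curvature, let $\theta>0$ and let $1\leq k\leq4$. Suppose that
$$
R(Z)+\theta Sf_k(Z)\geq0\qquad\mbox{for all } Z\in\Sigma_k,
$$
with equality at some $X\in\Sigma_k$ with $f_k(X)>0$. Put $D=Q(X)+\theta|\Ric|^2f_k(X)$. Then
\begin{eqnarray}
D&\geq&\frac{\theta^3}{12C_0}\,S^2f_1(X)\qquad\qquad\quad\mbox{if } k=1,\\
D&\geq&\frac12|W|^2\ \geq\ \frac{\theta^2}{8}\,S^2f_k(X)\qquad\mbox{if } k=2,3,4.
\end{eqnarray}
\vskip 2mm

{\bf \underline{Proof.}} \quad By homogeneity we may assume $f_k(X)=1$. By (2.2) we may assume that $\ell=\theta S$ is positive.

Let $\mathcal T=[\mathfrak g,X]$ be the tangent space at $X$ of the conjugacy class of $X$. Every Hermitian form $P$ on $\mathcal T$ can be written as $P(Z)=\sum p_a|\tr(U_aZ)|^2$ with $p_a\in\mathbb R$ and $U_a\in\mathfrak g$. For two such forms set
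$$
\langle P,P'\rangle=\sum_a p_aP'([U_a,X])=\sum_{a,b}p_ap'_b\,\big|\tr(X[U_a,U'_b])\big|^2.
$$
The first sum does not depend on the representation of $P'$, and the second is symmetric. So this is a well defined symmetric bilinear pairing, and it is nonnegative on nonnegative forms. Restricting $R$ to $\mathcal T$, we can write (2.3) as
\begin{equation}
Q(X)=|W|^2+\frac12\langle R,R\rangle.
\end{equation}

First let $k=4$. The weight is constant on the conjugacy class. So for each $A\in\mathfrak g$, the function $R(e^{zA}Xe^{-zA})$ of $z\in\mathbb C$ has a minimum at $0$. Its derivatives $\partial_z$ and $\partial_z\partial_{\bar z}$ give $[X,W]=0$ and $R\geq0$ on $\mathcal T$. Hence $D\geq|W|^2$. The commuting matrices $X$ and $W$ are both upper triangular in some unitary frame, and in that frame
$$
\ell=-\tr(WX)\leq\sum|W_{ii}|\leq2|W|.
$$
This proves (2.7) for $k=4$.

Now let $k\leq3$, and use the frame chosen above. The function $f_k$ is smooth near $X$. Let $P$ be the restriction to $\mathcal T$ of its complex Hessian at $X$. We claim that
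\begin{equation}
\begin{split}
\partial_z\big|_{z=0}\,f_k(e^{zA}Xe^{-zA})&=\tr(HA),\\
P([A,X])&=|\tr(HA)|^2+\sum_{i<j}(c_i-c_j)|A_{ji}|^2.
\end{split}
\end{equation}
Put $\gamma=e^{zA}$. For $k=2,3$ we have $X^d=p(X)E_{14}$, so
$$
d\,\log f_k(\gamma X\gamma^{-1})=\log|\gamma e_1|^2+\log|e_4^{\,t}\gamma^{-1}|^2.
$$
At $z=0$, the derivatives $\partial_z$ of the two terms on the right are $A_{11}$ and $-A_{44}$. Their derivatives $\partial_z\partial_{\bar z}$ are $\sum_{j>1}|A_{j1}|^2$ and $\sum_{i<4}|A_{4i}|^2$. For $k=1$ the same formula holds with $e_1\wedge e_2$ and $e_3\wedge e_4$ in place of $e_1$ and $e_4$. The first derivatives are then $A_{11}+A_{22}$ and $-A_{33}-A_{44}$, and both mixed derivatives equal $\sum_{i\leq2<j}|A_{ji}|^2$. This gives (2.9).

Since $R+\ell f_k$ has a minimum on $\Sigma_k$ at $X$, the form $L=R+\ell P$ is nonnegative on $\mathcal T$, and
\begin{equation}
\tr(W[A,X])=-\ell\,\tr(HA)\qquad\mbox{for all } A\in\mathfrak g.
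\end{equation}
Varying $X$ inside $\mathfrak n$, we also get
\begin{equation}
W_{ji}=-\frac{\ell}{d\,p(X)}\,\frac{\partial p}{\partial X_{ij}}\qquad\mbox{whenever } E_{ij}\in\mathfrak n.
\end{equation}

We expand $\langle R,R\rangle=\langle L,L\rangle-2\ell\langle R,P\rangle-\ell^2\langle P,P\rangle$ and compute the last two pairings. By (2.9),
\begin{eqnarray*}
\langle R,P\rangle&=&\sum_\alpha\lambda_\alpha P([\varphi_\alpha,X])\ =\ R(H)+\sum_{i<j}(c_i-c_j)B_{ij}\\
&=&\sum_{i,j}\Big(c_ic_j+\frac12|c_i-c_j|\Big)B_{ij}.
\end{eqnarray*}
If $c_i\geq c_j$, the coefficient of $B_{ij}$ equals $\frac14-(\frac12-c_i)(\frac12+c_j)$. Since $|c_i|\leq\frac12$ and $B_{ij}\geq0$, we conclude that
\begin{equation}
\ell\,\langle R,P\rangle\leq\frac{\ell S}{4}\leq\theta|\Ric|^2.
\end{equation}

For $c_i>c_j$, use (2.4) to choose $U_{ij}\in\mathfrak p$ with $[X,U_{ij}]=E_{ij}$. Then $\tr(U_{ij}[A,X])=A_{ji}$. By (2.9) and (2.10),
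\begin{equation}
P(Z)=\ell^{-2}|\tr(WZ)|^2+\sum_{c_i>c_j}(c_i-c_j)|\tr(U_{ij}Z)|^2\qquad\mbox{for } Z\in\mathcal T.
\end{equation}
For any $U\in\mathfrak g$ we have $\tr(X[U_{ij},U])=\tr(E_{ij}U)$. This is zero for $U\in\mathfrak p$, and it is $W_{ji}$ for $U=W$. Hence $\ell^2\langle P,P\rangle=2\sum_{i<j}(c_i-c_j)|W_{ji}|^2$. Together with (2.8) and (2.12), this yields
\begin{equation}
D\geq\frac12\langle L,L\rangle+|W|^2-\sum_{i<j}(c_i-c_j)|W_{ji}|^2.
\end{equation}

Let $k=2$ or $3$. Then $W_{41}=0$ by (2.11), and $c_i-c_j\leq\frac12$ unless $(i,j)=(1,4)$. So $D\geq\frac12|W|^2$. From (2.11), $|p(X)|=1$ and the arithmetic-geometric mean inequality we get
$$
|W|^2\geq\frac{\ell^2}{4}\big(|X_{12}|^2+|X_{13}|^2+|X_{24}|^2+|X_{34}|^2\big)\geq\frac{\ell^2}{2}\qquad\mbox{if } k=2,
$$
$$
|W|^2\geq\frac{\ell^2}{9}\big(|X_{12}|^{-2}+|X_{23}|^{-2}+|X_{34}|^{-2}\big)\geq\frac{\ell^2}{3}\qquad\mbox{if } k=3.
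$$
This completes the proof of (2.7).

It remains to treat $k=1$. Here $X=sE_{13}+s^{-1}E_{24}$ for some $s>0$. By (2.11),
$$
W=W'-\frac{\ell}{2}\big(s^{-1}E_{31}+sE_{42}\big)\qquad\mbox{with } W'\in\mathfrak p,
$$
and (2.14) becomes
\begin{equation}
D\geq\frac12\langle L,L\rangle+|W'|^2.
\end{equation}
To bound the right side from below we use the full real Hessian. For $A\in\mathfrak g$ and $\zeta\in\mathbb C$, consider the curve
$$
X(z)=e^{zA}(X+z\zeta E_{14})e^{-zA}\in\Sigma_1
$$
and the function $\Phi(z)=R(X(z))+\ell f_1(X(z))$. Since $\Lambda^2(X+z\zeta E_{14})=\Lambda^2X$, the term $f_1(X(z))$ does not depend on $\zeta$. Therefore $L(E_{14})=B_{14}$, and
$$
\Phi_{z\bar z}(0)=L([A,X]+\zeta E_{14}),\qquad \Phi_{zz}(0)=\sigma(A)+2\zeta\,\tr(A[E_{14},W]),
$$
where $\sigma(A)$ does not depend on $\zeta$. As $\Phi$ has a minimum at $0$, we have $\Phi_{z\bar z}(0)\geq|\Phi_{zz}(0)|$. Adding these inequalities for $\zeta$ and $-\zeta$ gives
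$$
L([A,X])+|\zeta|^2B_{14}\geq2|\zeta|\,\big|\tr(A[E_{14},W])\big|
$$
for all $\zeta$. Hence $|\tr(A[E_{14},W])|^2\leq B_{14}\,L([A,X])$. In particular $[E_{14},W]$ is orthogonal to the centralizer of $X$ for the trace form, so it lies in $\mathcal T$. Write $L(Z)=\sum|\tr(V_aZ)|^2$ on $\mathcal T$, take $A=V_a$ and sum over $a$. We obtain
\begin{equation}
L([E_{14},W])\leq B_{14}\langle L,L\rangle\leq\|R\|\,\langle L,L\rangle.
\end{equation}

On the other hand,
\begin{equation}
[E_{14},W]=[E_{14},W']-\frac{\ell}{2}\,Y,\qquad Y=sE_{12}-s^{-1}E_{34}=[X,E_{32}].
\end{equation}
The K\"{a}hler symmetry $R_{1\bar34\bar2}=R_{1\bar24\bar3}$ gives
$$
R(X)+R(Y)=s^2(B_{13}+B_{12})+s^{-2}(B_{24}+B_{34})\geq0.
$$
We have $R(X)=-\ell$, and $P(Y)=1$ by (2.9). Thus $L(Y)\geq2\ell$.

The matrix $Z=[E_{14},W']$ lies in $\mathfrak n\subset\mathcal T$, so $\tr(U_{ij}Z)=0$. Also $\tr(W[E_{14},W])=0$, and $\tr(WY)=0$ by (2.10), so $\tr(WZ)=0$. By (2.13) we get $P(Z)=0$, and hence $L(Z)=R(Z)\leq4\|R\|\,|W'|^2$. Now apply the triangle inequality for the seminorm $\sqrt L$ to (2.17). With (2.16), the Cauchy-Schwarz inequality and (2.15), it gives
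$$
\frac{\ell^3}{2}\leq\frac{\ell^2}{4}L(Y)\leq\|R\|\Big(\sqrt{\langle L,L\rangle}+2|W'|\Big)^2\leq6\,\|R\|\,D.
$$
In view of (2.2), this proves (2.6). \hfill $\Box$

\section*{3. Maximum Principle Argument}

\setcounter{section}{3} \setcounter{equation}{0}
\qquad To use Lemma 1 on a solution we need a maximum principle which requires no curvature bound. The following is a version of the one in [8].\vskip 3mm

{\bf \underline{Lemma 2}} \ \ \ Let $g(t)$, $0\leq t\leq T$, be a complete solution of (1.1) with nonnegative Ricci curvature. Let $u$ be continuous on $M\times[0,T]$, and let $C\geq1$. Suppose that near each point where $tu>C$ there is a smooth function $v\leq u$ which satisfies $v=u$ and $(\partial_t-\Delta)v\leq-u^2$ at that point. Then $tu\leq C$ everywhere.\vskip 3mm

{\bf \underline{Proof.}} \quad Since we may shorten the time interval, it suffices to show that $Tu(x_0,T)\leq C$ for a given $x_0$. Let $\rho(x,t)$ be the distance from $x_0$ to $x$ at time $t$. It is nonincreasing in $t$ and $g(T)$ is complete, so its sublevel sets in $M\times[0,T]$ are compact. In particular the Ricci curvature is bounded on $\{\rho\leq1\}$. By Lemma 8.3(a) of Perelman [19], this bound gives a constant $K\geq0$ such that $(\partial_t-\Delta)\rho\geq-K$ on $\{\rho>1\}$, in the sense of smooth upper barriers.

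Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. For $a>KT+2$, put $\phi=\chi^2\big((\rho+Kt)/a\big)$. Then $\phi=1$ on $\{\rho\leq2\}$. Wherever $\phi>0$ we have, in the sense of smooth lower barriers,
$$
(\partial_t-\Delta)\phi+\frac{|\nabla\phi|^2}{\phi}\leq\frac{C'}{a^2},
$$
where $C'$ depends only on $\chi$. The function $t\phi u$ attains its maximum. Suppose that the maximum exceeds $C$. At the maximum point we replace $u$ by $v$, and $\phi$ by its barrier. There $\nabla(\phi v)=0$ and
$$
0\leq(\partial_t-\Delta)(t\phi v)\leq\phi u-t\phi u^2+\frac{C'tu}{a^2},
$$
so $t\phi u\leq1+C'T/a^2$. In either case $Tu(x_0,T)\leq C+C'T/a^2$. Now let $a\to\infty$. \hfill $\Box$

\vskip 3mm
{\underline{\bf Proof of the theorem.}}

For $1\leq k\leq 4$ and $\theta\geq0$, consider the following statement.
\begin{enumerate}
\item[$P_k(\theta)$:] For every $\varepsilon>0$ there is a constant $C$ such that every solution as in the theorem satisfies
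$$
R(X)+\theta Sf_k(X)\geq-\Big(\varepsilon S+\frac Ct\Big)|X|^2\qquad\mbox{for all } X\in\Sigma_k.
$$
\end{enumerate}
The corresponding statement $P_0(0)$ on $\Sigma_0$ holds by hypothesis, and $P_4(0)$ is the theorem. So we fix $k$, assume $P_{k-1}(0)$, and prove $P_k(0)$.

We begin with a criterion for $P_k(\theta)$, where $\theta>0$. Let $I$ be the tensor $\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj}$. It has $I(X)=|\tr X|^2+|X|^2$ and scalar curvature $20$. For $X\in\Sigma_k$ with $|X|=1$, the expression
$$
F_X(R)=R(X)+\theta Sf_k(X)
$$
is a linear function of $R$. We have $1\leq F_X(I)\leq5+20\,\theta f_k(X)$, and $|F_X(E)|\leq\|E\|F_X(I)$ for every K\"{a}hler curvature tensor $E$. Given $\varepsilon>0$ and a solution, define the continuous functions
$$
h=\max_{X\in\Sigma_k,\ |X|=1}\frac{-F_X(R)}{F_X(I)},\qquad u=h-\varepsilon S.
$$

Consider a point where $u>0$, so that $h\geq u>0$, and let $X$ attain the maximum there. The tensor $\widetilde R=R+hI$ has nonnegative bisectional curvature and scalar curvature $\widetilde S=S+20h$. It satisfies $\widetilde R+\theta\widetilde Sf_k\geq0$ on $\Sigma_k$, with equality at $X$. Write $f=f_k(X)$. From now on $W$ and $D=F_X(Q_{\widetilde R})$ refer to $\widetilde R$ and $X$. Since $\theta\widetilde Sf=-\widetilde R(X)\leq C_0\widetilde S$, we have
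\begin{equation}
\theta f\leq C_0,\qquad F_X(I)\leq5+20C_0.
\end{equation}
As $Q$ is quadratic, (2.2) gives $\|Q_{\widetilde R}-Q_R\|\leq C_1h\widetilde S$ with an absolute constant $C_1$. Put $C_2=(C_1+1)(5+20C_0)$, and suppose that at the point
\begin{equation}
D\geq C_2\,h\widetilde S.
\end{equation}
Extend the unitary frame by parallel translation along radial geodesics, and then in time as an evolving frame. Keep the entries of $X$ constant. The smooth function $v=-F_X(R)/F_X(I)-\varepsilon S$ touches $u$ from below. By (2.1), (3.1) and (3.2), at the point we have
$$
(\partial_t-\Delta)v=-\frac{F_X(Q_R)}{F_X(I)}-\varepsilon|\Ric|^2\leq-\frac{D}{F_X(I)}+C_1h\widetilde S\leq-h\widetilde S\leq-u^2.
$$
So if (3.2) holds wherever $tu>C$, with $C\geq1$, then Lemma 2 gives $h\leq\varepsilon S+C/t$. Since $F_X(I)\leq5+20\theta$ for all unit $X$, we have the following criterion.
\begin{enumerate}
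\item[$(*)$] $P_k(\theta)$ holds if for every $\varepsilon>0$ there is a constant $C\geq1$, independent of the solution, such that (3.2) holds wherever $tu>C$.
\end{enumerate}

Next we show that $P_k(\theta)$ holds for some $\theta$. Let $k=1$. A matrix $X\in\Sigma_1$ either has rank at most one, or equals $X_{13}E_{13}+X_{24}E_{24}$ in a suitable frame. As $B_{13},B_{24}\geq0$, in both cases $R(X)\geq-2C_0Sf_1(X)$. So $P_1(2C_0)$ holds.

Let $k\geq2$ and $\theta\geq16C_0$. Apply $P_{k-1}(0)$ with $\varepsilon/2$. It gives $C\geq1$ such that, wherever $tu>C$, we have $R(Z)\geq-\frac h2|Z|^2$ on $\Sigma_{k-1}$. At such a point
\begin{equation}
\widetilde R(Z)\geq\frac h2|Z|^2\qquad\mbox{for all } Z\in\Sigma_{k-1}.
\end{equation}
Since $\widetilde R(X)\leq0$, the matrix $X$ is not in $\Sigma_{k-1}$. So $f>0$ and Lemma 1 applies. By (2.5) there is $Z\in\Sigma_{k-1}$ with $|Z-X|\leq2\sqrt f$, and then $|Z|\geq\frac12$ by (3.1). Expanding $\widetilde R(Z)$ about $X$ and using (3.3), we get
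$$
\frac h8\leq\widetilde R(Z)\leq4|W|\sqrt f+4C_0\widetilde Sf.
$$
By (2.7), $\widetilde S\sqrt f\leq2|W|/\theta$ and $|W|^2\leq2D$. Therefore
$$
h\widetilde S\leq64\Big(\frac2\theta+\frac{4C_0}{\theta^2}\Big)D.
$$
This implies (3.2) once $\theta$ exceeds an absolute constant. For such $\theta$, $P_k(\theta)$ holds by $(*)$.

Let $\theta_*$ be the infimum of all $\theta\geq0$ for which $P_k(\theta)$ holds. Since $f_k(X)\leq|X|^2$ and $\varepsilon$ is arbitrary, $P_k(\theta_*)$ holds as well. We claim that $\theta_*=0$.

Assume that $\theta_*>0$, and take $\theta\in[\theta_*/2,\theta_*)$. Apply $P_k(\theta_*)$ with $\varepsilon/2$. It gives $C\geq1$ such that $R(X)+\theta_*Sf\geq-h/2$ wherever $tu>C$. At such a point
$$
(\theta_*-\theta)\widetilde Sf=\widetilde R(X)+\theta_*\widetilde Sf\geq\frac h2.
$$
In particular $f>0$. By Lemma 1 there is $c_*>0$, depending only on $\theta_*$, such that
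$$
D\geq c_*\widetilde S^2f\geq\frac{c_*}{2(\theta_*-\theta)}\,h\widetilde S.
$$
Thus (3.2) holds if $\theta_*-\theta\leq c_*/(2C_2)$. This condition does not involve $\varepsilon$, so $(*)$ gives $P_k(\theta)$ for some $\theta<\theta_*$, which is a contradiction. Hence $P_k(0)$ holds, and the theorem follows by induction on $k$. \hfill $\Box$

\vskip 3mm
{\underline{\bf Proof of the corollary.}}

(a) Li and Ni [16] proved, without any curvature bound, that a complete ancient solution with nonnegative orthogonal bisectional curvature has nonnegative bisectional curvature. Apply the theorem on $[t_0,0]$, let $t_0\to-\infty$, and then let $\varepsilon\to0$.

(b) The soliton vector field is complete by [22]. So the soliton generates a complete ancient solution whose time slices are all isometric, and its curvature operator is nonnegative by (a). By Hamilton's strong maximum principle ([12], Section 8), which is a local statement, the null space $\mathcal N$ of the form $R$ is invariant under parallel translation.

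Since the bisectional curvature is positive, the metric is locally irreducible and not Ricci flat. If it is locally symmetric, it has constant holomorphic sectional curvature. By Berger's theorem the restricted holonomy group is therefore $U(m)$, and $\mathcal N$ is an ideal of $\mathfrak{gl}(m,\mathbb C)$. A nonzero ideal contains $E_{12}$ or the identity matrix. But $R(E_{12})=B_{12}>0$ and $R(\mathrm{id})=S>0$, so $\mathcal N=0$. Finally, a nonzero decomposable real $2$-form has nonzero $(1,1)$-part, so the sectional curvature is positive. \hfill $\Box$

\end{document}
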